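\documentclass{amsart}
\usepackage{amsmath, amssymb, mathrsfs}

\newtheorem{Teo}{Theorem}[section]
\newtheorem{Prop}[Teo]{Proposition}
\newtheorem{Lema}[Teo]{Lemma}
\newtheorem{Cor}[Teo]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Teo]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VR}{\mathcal{O}}
\newcommand{\MI}{\mathfrak{m}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\length}{length}

\begin{document}
\title{On alterations and local uniformization of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every projective variety of dimension $d$ over an algebraically closed field of characteristic $p>0$ has a smooth separable alteration whose degree is a power of $p$ and is bounded in terms of $d$ alone. The bound is independent of the variety and of $p$. In particular, all valuations of a function field admit local uniformization in one extension whose degree is bounded in terms of the transcendence degree.
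\end{abstract}

\maketitle

\section{Introduction}

The key polynomials of MacLane \cite{Mac} and Vaqui\'e \cite{Vaq} describe the extensions of a valuation from $K$ to $K[x]$. Their limit version is compared with abstract limit key polynomials in \cite{Nov}. A main reason to study these objects is that they measure the defect \cite{Vaq2}, which is the obstruction to local uniformization in positive characteristic (see \cite{CM}). Local uniformization and resolution of singularities are known up to dimension three \cite{CP}. In higher dimension they are open.

Both problems can be solved after a finite extension of the function field. This was proved by de Jong \cite{dJ}, and the later work asks how small the extension can be. Gabber made its degree prime to a given $\ell\neq p$ \cite{ILO}, and Temkin made it a power of $p$ \cite{Tem2}. For one valuation, Knaf and Kuhlmann obtained a Galois extension \cite{KK} and Temkin a purely inseparable one \cite{Tem1}. These theorems control the nature of the extension but not its size. In the proofs, the degree depends on the singularities, through the genus of auxiliary curves or through the valuation. Our main result removes this dependence.

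An \textbf{alteration} is a proper, surjective and generically finite morphism of varieties. We write snc for strict normal crossings.

\begin{Teo}\label{main}
For every $d$ there is an integer $N(d)$ with the following property. Let $k$ be an algebraically closed field of characteristic $p>0$, let $X$ be a projective variety of dimension $d$ over $k$, and let $Z\subsetneq X$ be closed. Then there is a separable alteration $\varphi:X'\lra X$ such that
\begin{description}
\item[(i)] $X'$ is smooth and projective, and $\varphi^{-1}(Z)$ is the support of an snc divisor;
\item[(ii)] $\deg\varphi$ is a power of $p$ and $\deg\varphi\leq N(d)$.
\end{description}
\end{Teo}

Without the inequality in \textbf{(ii)}, this is Temkin's theorem \cite{Tem2}. For $p>N(d)$ the inequality forces $\varphi$ to be birational, but the point of the theorem is that it holds for every $p$. For small $p$ we do not prove resolution. We prove that the degree by which it can fail is bounded in each dimension.

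\begin{Cor}\label{corLU}
Let $F/k$ be a function field of transcendence degree $d$ and let $S\subset F^\times$ be finite. There is a separable extension $F'/F$, of $p$-power degree at most $N(d)$, with the following property. Every valuation ring $V$ of $F'/k$ dominates a regular local ring, essentially of finite type over $k$ and with fraction field $F'$, in which each element of $S\cap V$ is a unit times a monomial in a fixed regular system of parameters.
\end{Cor}

Thus the defect of the auxiliary extension, and the degrees of the key polynomials and limit key polynomials describing it, are at most $N(d)$ for all valuations at once.

The proof has three steps. First we find a birational model on which degrees and discriminants of local projections are bounded. This refines Albanese's method of projecting from singular points, which gives models with multiplicities at most $d!$ (see \cite[Section 12]{Cut}). In characteristic $p$ a bound on multiplicities does not bound wild ramification, so we also compare multiplicities with colengths, in the spirit of Lech and Mumford (see \cite{MS}). Next we fiber this model by curves. Their genus is unbounded, but we show that the local monodromy groups have bounded order. Finally we show that ramification of bounded local order is made tame by a global $p$-extension of bounded degree. The part of this step that concerns inertia prime to $p$ is close to an argument of Pirutka \cite{Pir}, and the passage to $p$-power degree uses \cite{Tem2}. The induction is then completed as in the work of de Jong and Gabber.

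Section \ref{graded} contains a counting argument with graded pieces of a valuation. Sections \ref{models}, \ref{fibrations} and \ref{ramification} carry out the three steps. Theorem \ref{main} and its corollary are proved in Section \ref{proof}.

\section{Graded pieces and discriminants}\label{graded}

From now on $k$ is algebraically closed of characteristic $p>0$. A \textbf{model} of a function field is a normal projective variety with that function field. Valuations of function fields are trivial on $k$. We write $e(\mathfrak a)$ for the multiplicity of an ideal, $e(\mathfrak a;D)$ for its multiplicity on a divisor $D$, and $\overline{\mathfrak a}$ for its integral closure.

For $\gamma\in\Q^d$ let $|\gamma|$ be the sum of its coordinates. We order $\Q^d$ first by $|\gamma|$ and then lexicographically. For $q\geq1$ put
\[
\beta_q=\binom{q+d-1}{d}.
\]

Let $\nu$ be a valuation on a field $K\supseteq k$ with value group $\Z^d$ and residue field $k$, and let $L/K$ be an extension of degree $e$. If $\theta\in L$ has characteristic polynomial $T^e+a_1T^{e-1}+\ldots+a_e$, set
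\[
\overline\nu(\theta)=\min_j \nu(a_j)/j .
\]
By the Newton polygon, this is the least value of $\theta$ under the extensions of $\nu$ to $L$. Hence $\overline\nu$ is ultrametric and $\overline\nu(a\theta)=\nu(a)+\overline\nu(\theta)$ for $a\in K$. Nonzero elements $\theta_i$ are \textbf{orthogonal} if $\overline\nu(\sum a_i\theta_i)=\min\overline\nu(a_i\theta_i)$ for all $a_i\in K$. They are then linearly independent over $K$.

\begin{Lema}\label{count}
Let $U\subseteq L$ be a $k$-subspace such that $\overline\nu(U\setminus\{0\})$ has at most $b$ elements in each class of $\Q^d/\Z^d$. Then $U$ contains $\rho\leq e$ orthogonal elements with $\dim_kU\leq\rho b$.
\end{Lema}
\begin{proof}
Let $U_\gamma=\{\theta\in U\mid\overline\nu(\theta)\geq\gamma\}/\{\theta\in U\mid\overline\nu(\theta)>\gamma\}$. In each class choose $\gamma$ with $\dim U_\gamma$ maximal, and lift a basis of $U_\gamma$ to $U$. In a $K$-linear combination of these lifts, the terms of least value come from a single class. They cannot cancel, because the residue field is $k$. So the lifts are orthogonal, and their number $\rho$ is at most $e$. Therefore $\dim U=\sum_\gamma\dim U_\gamma\leq\rho b$.
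\end{proof}

Taking integral parts shows that the set $\{\gamma\in\Q_{\geq0}^d\mid|\gamma|<q\}$ has at most $\beta_q$ elements in each class. For $|\gamma|\leq q$ the bound is $\binom{q+d}{d}=(1+d/q)\beta_q$. In the applications, $K\subset k((t_1,\ldots,t_d))$ and $\nu$ is the least exponent of a power series.

\begin{Cor}\label{globalcount}
If $H$ is an ample and globally generated divisor on a normal projective variety $Y$ of dimension $d$, then $h^0(Y,qH)\leq(1+d/q)\beta_qH^d$.
\end{Cor}
\begin{proof}
General sections $s_0,\ldots,s_d$ give a finite map $Y\lra\PP^d$ of degree $H^d$. For $\theta\in U=s_0^{-q}H^0(Y,qH)$, the coefficient $a_j$ is a polynomial of degree at most $jq$ in the $t_i=s_i/s_0$. Now apply Lemma \ref{count}.
\end{proof}

Let $y$ be a closed point of a normal variety $Y$ of dimension $d$, and let $\VR$ be the henselization of $\VR_{Y,y}$. For a system of parameters $t=(t_1,\ldots,t_d)$ of $\VR_{Y,y}$, let $A_t$ be the henselization of $k[t]$ at the origin. Then $\VR$ is finite over $A_t$ of degree $e((t))$. If $dt=dt_1\wedge\ldots\wedge dt_d$ is nonzero, we denote its divisor on $\Spec\VR$ by $R_t$.

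\begin{Prop}\label{local}
Put $e=e((t))$ and $\lambda=\length\bigl(\VR/\overline{(t)^q}\bigr)$.
\begin{description}
\item[(i)] We have $\lambda\leq e\beta_q$.
\item[(ii)] If $\lambda>(e-1)\beta_q$, then the ideal $(t)$ is generated by a system of parameters $t'$ with $dt'\neq0$ for which there is a nonzero $\delta\in A_{t'}$, of order at most $e(d+2)(q+1)$, with $\dv(\delta)\geq R_{t'}$ on $\Spec\VR$.
\end{description}
\end{Prop}
\begin{proof}
Let $K\subseteq L$ be the fraction fields of $A_t\subseteq\VR$. Then $|\nu|$ is the order valuation of $A_t$. Let $V$ be its valuation ring and $\widetilde V$ the integral closure of $V$ in $L$. We have
\[
\widetilde V=\{\xi\in L\mid|\overline\nu(\xi)|\geq0\}\quad\mbox{and}\quad\overline{(t)^q}=\{\theta\in\VR\mid|\overline\nu(\theta)|\geq q\}.
\]
The ring $\widetilde V$ is the intersection of the Rees valuation rings of $(t)$, so it depends only on this ideal. Lemma \ref{count}, applied to a linear complement of $\overline{(t)^q}$ in $\VR$, gives \textbf{(i)}.

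In case \textbf{(ii)}, the same lemma gives an orthogonal basis $\theta_1,\ldots,\theta_e\in\VR$ of $L/K$ with $|\overline\nu(\theta_i)|<q$. If $\sum a_i\theta_i\in\widetilde V$, then $|\nu(a_i)|>-q$ for all $i$. Hence
\begin{equation}\label{index}
t_1^q\widetilde V\subseteq V\theta_1+\ldots+V\theta_e\subseteq\widetilde V.
\end{equation}

The module $\Omega=\Omega_{\widetilde V/k}$ is free of rank $d$ over the semilocal principal ideal domain $\widetilde V$. Let $x_1,\ldots,x_r$ generate the maximal ideal of $\VR_{Y,y}$. Let $\Omega_0\subseteq\Omega$ be generated by the differentials of
\begin{equation}\label{list}
t_1,\ldots,t_d,\ t_1x_1,\ldots,t_1x_r.
\end{equation}
By the Leibniz rule, $t_1\,d\theta\in\Omega_0$ for $\theta\in\VR$. Also $t_1\,da\in\Omega_0$ for $a\in V$, because $V$ is a localization of $A_t[t_2/t_1,\ldots,t_d/t_1]$. Differentiating $t_1^q\xi=\sum a_i\theta_i$ for $\xi\in\widetilde V$, we obtain $t_1^{q+1}\Omega\subseteq\Omega_0$.

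Let $t'_1,\ldots,t'_d$ be general $k$-linear combinations of the elements \eqref{list}. Then $(t')=(t)$ by Nakayama's lemma, and the $dt'_i$ form a basis of $\Omega_0$. Let $V'$ be the ring of the order valuation of $A_{t'}$. The module $\Omega_{\widetilde V/V'}$ is a quotient of $\Omega/\Omega_0$, so its Fitting ideal contains $t_1^{d(q+1)}$. This Fitting ideal is the different, since a finite extension of regular rings is a local complete intersection. As $t_1\widetilde V=t_1'\widetilde V$, the discriminant of $\widetilde V/V'$ has value at most $ed(q+1)$.

Now apply \eqref{index} to $t'$, and let $\delta\in A_{t'}$ be the discriminant of the resulting basis $\theta'_1,\ldots,\theta'_e\in\VR$. Its order is at most $ed(q+1)+2eq$. In codimension one, $\delta$ is divisible by the discriminant of $\VR/A_{t'}$, and hence by the different. The divisor of the different is $R_{t'}$.
\end{proof}

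\section{Bounded models}\label{models}

In this section and the next one we assume $d\geq2$.

\begin{Def}
Let $Y$ be a normal projective variety of dimension $d$ and $D$ a reduced Weil divisor. The pair $(Y,D)$ is \textbf{$c$-bounded} if at every closed point there are a system of parameters $t$ and a nonzero $\delta\in A_t$ such that
\[
dt\neq0,\qquad e((t))\leq c,\qquad {\rm ord}(\delta)\leq c,\qquad \dv(\delta)\geq R_t+D\ \mbox{ on }\Spec\VR.
\]
\end{Def}

Fix a function field $F/k$ of transcendence degree $d$ and a finite set $S\subset F^\times$. On a model $Y$, let $D_Y$ be the sum of the prime divisors along which some element of $S$ has a zero or a pole.

\begin{Teo}\label{boundedmodel}
There is a constant $c$, depending only on $d$, such that $F$ has a model $Y$ for which $(Y,D_Y)$ is $c$-bounded.
\end{Teo}

Choose $q$, depending only on $d$, such that
\begin{equation}\label{choiceq}
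\frac dq+1-\frac{q^d}{d!\,\beta_q}\leq\frac1{8\,d!},
\end{equation}
and write $\beta=\beta_q$. Let $X$ be a model of $F$ with a very ample line bundle $\mathcal L$, and let $W_0=H^0(X,\mathcal L^m)$. For a subspace $W\subseteq W_0$, let $X_W\subseteq\PP(W)$ be the closure of the image of $X$.

If $\dim X_W=j<d$, then $\deg X_W\leq m^j\mathcal L^d$ by B\'ezout's theorem. Since $X_W$ is nondegenerate, $\dim W\leq m^{d-1}\mathcal L^d+d$. We call $W$ \textbf{large} if $\dim W\geq\frac12\dim W_0$. For $m\gg0$, every large $W$ therefore has $\dim X_W=d$.

For large $W$, let $Y_W$ be the normalization of $X_W$ in $F$, let $H$ be the pullback of a hyperplane, and let $D=D_{Y_W}$. Put
\[
a=H^d,\qquad b=D\cdot H^{d-1},\qquad h=h^0(Y_W,qH),
\]
\[
\Phi(W)=2a+b,\qquad\Psi(W)=a-h/\beta.
\]
For a closed point $x\in X_W$, let $W_x\subset W$ be the hyperplane of sections vanishing at $x$. The ideal $\mathfrak b=\MI_x\VR_{Y_W}$ has finite colength. We define
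\[
e=e(\mathfrak b),\qquad e_D=e(\mathfrak b;D),\qquad\lambda=\length\bigl(\VR_{Y_W}/\overline{\mathfrak b^q}\bigr),
\]
each being a sum over the points above $x$. The theorem rests on the following computation.

\begin{Lema}\label{drop}
If $W_x$ is large, then
\[
\Phi(W)-\Phi(W_x)\geq e+e_D\quad\mbox{and}\quad\Psi(W)-\Psi(W_x)\geq e-\lambda/\beta\geq0.
\]
\end{Lema}
\begin{proof}
Let $\widetilde Y$ be the normalized blowing up of $\mathfrak b$, with $\mathfrak b\VR_{\widetilde Y}=\VR(-E)$. The sections in $W_x$ generate $\VR(H-E)$. So there is a birational morphism $\widetilde Y\lra Y_{W_x}$ under which the hyperplane class pulls back to $H-E$. Denote the invariants of $W_x$ by $a',b',h'$. Then $a'=(H-E)^d=a-e$.

Every component of $D_{Y_{W_x}}$ is the birational image of a component of $E$ or of the strict transform $\widetilde D$. Since $H-E$ is nef,
\[
b'\leq(\widetilde D+E)\cdot(H-E)^{d-1}=(b-e_D)+e.
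\]
Finally, $h'=h^0\bigl(Y_W,\overline{\mathfrak b^q}\cdot\VR(qH)\bigr)\geq h-\lambda$. Proposition \ref{local} \textbf{(i)}, applied to a minimal reduction of $\mathfrak b$ at each point, gives $\lambda\leq e\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{boundedmodel}]
Put $C=16\,d!$. Call $x$ \emph{bad} if $e+e_D>C$ or $\lambda\leq(e-1)\beta$. Starting from $W_0$, replace $W$ by $W_x$ as long as there is a bad point $x$ and $W_x$ is large. By Lemma \ref{drop}, neither $\Phi$ nor $\Psi$ increases. At each step, either $\Phi$ drops by at least $C$ or $\Psi$ drops by at least $1$.

Let $a_0=m^d\mathcal L^d$. We always have $\Phi\geq0$, and Corollary \ref{globalcount} gives $\Psi\geq-(d/q)a\geq-(d/q)a_0$. As $m\to\infty$,
\[
\Phi(W_0)=2a_0+o(m^d),\qquad\Psi(W_0)=\Bigl(1-\frac{q^d}{d!\,\beta}\Bigr)a_0+o(m^d).
\]
By \eqref{choiceq}, the number of steps is at most $a_0/(4\,d!)+o(m^d)$. On the other hand, $\dim W_0=a_0/d!+o(m^d)$. Hence, for $m\gg0$, the process stops at a subspace $W$ without bad points.

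Let $y\in Y=Y_W$ lie above $x$, and let $t$ generate a minimal reduction of $\mathfrak b$ at $y$. The contributions of $y$ to $e$ and $e_D$ are at most $C$. Since $\lambda>(e-1)\beta$, and since Proposition \ref{local} \textbf{(i)} holds at the other points above $x$, the hypothesis of Proposition \ref{local} \textbf{(ii)} holds at $y$. Let $t'$ and $\delta$ be as given there. The direct image of $D$ on $\Spec A_{t'}$ has an equation $\delta_D$ of order $e((t');D)\leq C$. Then $t'$ and $\delta\delta_D$ satisfy the definition with $c=C(d+2)(q+1)+C$.
\end{proof}

\section{Fibrations with bounded inertia}\label{fibrations}

Let $B$ be a model of a function field $K$ and $M/K$ a finite Galois extension. The \textbf{inertia group} $I_b$ of $b\in B$ is the inertia group of a point above $b$ in the normalization of $B$ in $M$. It is defined up to conjugacy. It equals the image in $\Gal(M/K)$ of the absolute Galois group of the fraction field $K_b^{sh}$ of $\VR_{B,b}^{sh}$. Inertia groups can only grow under specialization.

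Fix $\ell\in\{3,5\}$ with $\ell\neq p$.

\begin{Teo}\label{fibration}
Let $(Y,D)$ be $c$-bounded. There are a blowing up $\widehat Y$ of $Y$ at smooth points outside $D$ and a morphism $\pi:\widehat Y\lra B=\PP^{d-1}$ with the following properties.
\begin{description}
\item[(i)] The generic fiber $C$ is a smooth, geometrically connected curve over $K=k(B)$. The exceptional divisors give at least three $K$-points of $C$. The divisor $D$ is finite and generically \'etale over $B$.
\item[(ii)] Let $M/K$ be the Galois extension generated by the geometric points of $D\cap C$ and of ${\rm Jac}(C)[\ell]$. Then all the groups $I_b$, $b\in B$, have order bounded in terms of $c$ and $d$.
\end{description}
\end{Teo}

Let $\mathcal L$ be very ample on $Y$ and let $\Gamma=H^0(Y,\mathcal L^m)$ with $m\gg0$. A tuple $s=(s_0,\ldots,s_d)\in\Gamma^{d+1}$ defines rational maps
\[
\sigma=(s_0:\ldots:s_d):Y\dashrightarrow\PP^d\quad\mbox{and}\quad\pi=(s_1:\ldots:s_d):Y\dashrightarrow\PP^{d-1}.
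\]
The Jacobian of $s$ is a section of $\omega_Y\otimes\mathcal L^{m(d+1)}$ on the smooth locus. If it is nonzero, let $R_s$ be its Weil divisor on $Y$.

Let $x$ be a closed point at which $s_1,\ldots,s_d$ do not all vanish. We define $i_x(s)$ as the local intersection number at $x$ of $R_s+D$ with the $d-1$ Cartier divisors defining the fiber of $\pi$ through $x$. We put $i_x(s)=\infty$ if the Jacobian is zero or the intersection is not proper at $x$. The main point is that a general $s$ controls this number at all points at once.

\begin{Lema}\label{generic}
Put $c'=c(2d+1)^{d-1}(c+2d^2)$. For general $s$, we have $i_x(s)\leq c'$ for every $x$.
\end{Lema}
\begin{proof}
The divisors $R_s+D$ are the fibers of one divisor on $Y\times\Gamma^{d+1}$. The number $i_x(s)$ is the local degree at $(x,s)$ of the map from this divisor to the smooth variety $\PP^{d-1}\times\Gamma^{d+1}$. So it is upper semicontinuous in $(x,s)$. It suffices to show that, for fixed $x$, the condition $i_x(s)>c'$ has codimension at least $d+1$.

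By symmetry we may fix $s_1$ with $s_1(x)\neq0$. Subtracting multiples of $s_1$ from the other sections does not change $i_x$, so we may assume that they vanish at $x$. Put
\[
T=(T_1,\ldots,T_d)=(s_0/s_1,s_2/s_1,\ldots,s_d/s_1).
\]
In the vector space of such $T$, the condition $i_x>c'$ defines a closed cone. We will find a subspace of dimension $d+1$ which meets this cone only at the origin.

Take $t$ and $\delta$ at $x$ as in the definition of $c$-bounded, and let $\delta_0$ be the initial form of $\delta$. Let $a_0<\ldots<a_d\leq2d+1$ be positive integers prime to $p$. For each $a=a_j$ put
\[
G^{(j)}=(t_1^a,\ t_2^a-\lambda_2t_1^a,\ \ldots,\ t_d^a-\lambda_dt_1^a)
\]
with general $\lambda_i\in k$. The Jacobian determinant of $G^{(j)}$ is $J_j=a^d(t_1\cdots t_d)^{a-1}$. The last $d-1$ entries of $G^{(j)}$ and the form $\delta_0J_j$ have no common zero in $\PP^{d-1}$.

Let $\mu=c+2d^2+2d+2$ and suppose that $Y\subseteq\PP^r$ via $\mathcal L$. Every $\theta\in\MI_x$ satisfies $\theta^c\in(t)$, by its characteristic polynomial. Hence $\MI_x^{rc\mu}\subseteq(t)^\mu$. So, for $m\geq rc\mu$, a bound independent of $x$, we can choose tuples $T^{(j)}\equiv G^{(j)}$ modulo $(t)^\mu$ in our vector space.

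Consider $T=\sum u_jT^{(j)}$ with $u\in k^{d+1}\setminus\{0\}$. Let $j$ be the least index with $u_j\neq0$, and put $f=\delta\cdot dT/dt$. Since $\dv(\delta)\geq R_t$, we have $\delta\cdot\eta/dt\in\VR$ for every $\eta\in\bigwedge^d\Omega_{\VR/k}$. Therefore $f\in\VR$, and modulo $(t)^{\mu-1}$ it is $\delta$ times the Jacobian determinant of $\sum_iu_iG^{(i)}$.

It follows that $T_2,\ldots,T_d,f$ agree, up to higher powers of $(t)\VR$, with forms in $t$ having no common zero. These forms have degrees $a_j,\ldots,a_j$ and $\deg(\delta_0J_j)\leq c+2d^2$. Suitable powers of $T_2,\ldots,T_d,f$ then generate a reduction of a power of $(t)$, which gives
\[
e((T_2,\ldots,T_d,f))=e((t))\cdot a_j^{d-1}\deg(\delta_0J_j)\leq c'.
\]
Since $\dv(f)=\dv(\delta)-R_t+R_s\geq R_s+D$, we conclude that $i_x\leq c'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibration}]
Take $s$ general. Then $\sigma$ is a finite morphism, of degree $n\geq3$. It is \'etale over $o=(1:0:\ldots:0)$, and $\sigma^{-1}(o)$ consists of $n$ smooth points outside $D$. Blowing them up gives $\pi:\widehat Y\lra B$. Its fibers $C_b$ are the preimages of the lines through $o$, and the exceptional divisors are sections along which $\pi$ is smooth. By Lemma \ref{generic}, $D$ is finite over $B$.

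Call $x$ \emph{special} if $\pi$ is not smooth at $x$, or if $x\in D$ and $\pi|_D$ is not \'etale at $x$. There are three cases.
\begin{itemize}
\item The point is singular on $Y$ or on $D$. Such points form a set of dimension at most $d-2$.
\item The point is smooth on $Y$ and $d\pi$ is not surjective. This imposes $2$ conditions on the $1$-jet of $s$.
\item The point is smooth on $D$ and $d(\pi|_D)$ is singular. This imposes $1$ condition.
\end{itemize}
The space $\Gamma$ separates $1$-jets at any $d$ points. So, for $j\leq d$ and general $s$, the $j$-tuples of distinct special points lying in one fiber form a set of dimension at most
\[
j(d-2)-(j-1)(d-1)=d-1-j.
\]
For $j=1$ we see that the generic fiber has no special point. As it is integral and has a smooth rational point, \textbf{(i)} follows. For $j=d$ we see that every fiber has at most $d-1$ special points.

Put $\gamma=(d-1)c'$. To prove \textbf{(ii)}, it suffices to treat a closed point $b$.

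The scheme $D\times_B\Spec\VR^{sh}_{B,b}$ is a disjoint union of local schemes. Those at nonspecial points are sections, and the others have total degree at most $\gamma$. So $I_b$ acts on the geometric points of $D\cap C$ through a group of order at most $\gamma!$.

Let $g$ be the genus of $C$. The curve $C_b$ is generically reduced. Let $\widetilde C_b$ be the normalization of its reduction, let $\kappa\geq1$ be the number of components of $\widetilde C_b$, and let $\widetilde g$ be the sum of their genera. The map from $\widetilde C_b$ to the corresponding line is generically \'etale of degree $n$. At a nonspecial point, its different exponent is the local intersection number of $C_b$ with $R_s$. The total intersection number $\rho=R_s\cdot C_b$ is independent of $b$, and the special points contribute at most $\gamma$ to it. The Riemann--Hurwitz formula gives
\[
2g-2=-2n+\rho\quad\mbox{and}\quad2\widetilde g-2\kappa\geq-2n+\rho-\gamma.
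\]
Hence $2\widetilde g\geq2g-\gamma$.

We use \'etale cohomology with coefficients in $\Z/\ell$. Let $U\subseteq C_b$ be the open set on which $\pi$ is smooth, and let $\mathcal H=H^1(C_{\overline K})$. Consider
\[
H^1_c(U)\lra H^1(C_b)\overset{\rm sp}{\lra}\mathcal H\lra H^1(U).
\]
The specialization map ${\rm sp}$ comes from proper base change, and its image is fixed by $I_b$. To obtain the last map, pull back to a strictly henselian discrete valuation ring containing and dominating $\VR^{sh}_{B,b}$. The complex of nearby cycles computes $\mathcal H$, and it restricts to $\Z/\ell$ on $U$ by local acyclicity of smooth morphisms.

The composite is the natural map $H^1_c(U)\lra H^1(U)$, whose rank is $2\widetilde g$. So $I_b$ fixes pointwise a subspace $\mathcal H_0\subseteq\mathcal H$ of codimension at most $\gamma$. The action preserves the cup product pairing, because $k$ contains the $\ell$-th roots of unity. Hence $\tau-1$ induces a linear map $\mathcal H/\mathcal H_0\lra\mathcal H_0^\perp$ for each $\tau\in I_b$, and there are at most $\ell^{\gamma^2}$ such maps. Since $\mathcal H\cong{\rm Jac}(C)[\ell]$, we obtain $|I_b|\leq\gamma!\,5^{\gamma^2}$.
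\end{proof}

\section{Elimination of ramification in bounded degree}\label{ramification}

For a finite Galois extension $M/K$ and a valuation ring $V$ of $M$, the inertia group is
\[
I_V=\{\tau\in\Gal(M/K)\mid\tau f-f\in\MI_V\mbox{ for every }f\in V\}.
\]
It has a normal Sylow $p$-subgroup, and it is contained in the inertia group of the center of $V$ on any model. We say that $M/K$ is \textbf{everywhere unramified} if all the $I_V$ are trivial, and \textbf{everywhere tame} if all have order prime to $p$. When $K$ is extended or a model is refined, inertia groups are replaced by subgroups.

\begin{Teo}\label{kill}
Assume Theorem \ref{main} in dimension $r$. Let $B$ be a model of $K$ of dimension $r$, and let $M/K$ be a finite Galois extension with $|I_b|\leq n$ for all $b\in B$. Then there is a separable extension $K'/K$, of $p$-power degree bounded in terms of $n$ and $r$, such that $MK'/K'$ is everywhere tame.
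\end{Teo}

No bound on $[M:K]$ is assumed. We need four lemmas.

\begin{Lema}\label{approx}
Let $\mathcal V$ be a quasi-compact set of valuations of $K$. Every model of $K$ is dominated by one on which the inertia group of the center of each member of $\mathcal V$ is conjugate to a subgroup of the inertia group of some member of $\mathcal V$.
\end{Lema}
\begin{proof}
Let $V$ extend a member of $\mathcal V$ to $M$. It is the union of the local rings of its centers on the normalizations in $M$ of the models of $K$. For each $\tau\notin I_V$, some $f\in V$ has $\tau f-f\notin\MI_V$. Hence, on a suitable model, the inertia group of the center equals $I_V$. On a neighbourhood of the center, the inertia groups are conjugate to subgroups of $I_V$. Finitely many such neighbourhoods cover $\mathcal V$. Take a common refinement of the corresponding models.
\end{proof}

\begin{Lema}\label{tamepart}
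In the situation of Theorem \ref{kill}, there are a separable extension $K_1/K$, of degree bounded in terms of $n$ and $r$, and a model of $K_1$ on which all inertia groups of $MK_1/K_1$ are $p$-groups of order at most $n$.
\end{Lema}
\begin{proof}
By Lemma \ref{approx}, we may assume that each $I_b$ has a normal Sylow $p$-subgroup $P_b$. After a separable alteration of degree at most $N(r)$, we may also assume that $B$ is smooth and that $M$ is \'etale outside an snc divisor $\Delta$. Blowing up the strata of $\Delta$ in order of increasing dimension, we arrange that $\Delta=\Delta_1\cup\ldots\cup\Delta_r$, with each $\Delta_i$ smooth but possibly disconnected or empty.

A line bundle on $B$ is trivial on each member of some cover by $r+1$ open sets. So there are $f_{i0},\ldots,f_{ir}\in K^\times$ such that, at each point, one of them is a local equation of $\Delta_i$. Let $n'$ be the prime-to-$p$ part of $n!$. Let $K_1$ be generated by the $n'$-th roots of all the $f_{ij}$.

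The fixed field of $P_b$ in $MK_b^{sh}$ is Galois over $K_b^{sh}$, has degree dividing $n'$, and is unramified outside $\Delta$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, it is contained in $K_1K_b^{sh}$. So the inertia groups on the normalization of $B$ in $K_1$ are subgroups of the groups $P_b$.
\end{proof}

\begin{Lema}\label{wildpart}
Suppose that $\dim B=r$ and that all the $I_b$ are $p$-groups of order at most $n$. Then there is a separable extension $K'/K$, of degree at most $(n!)^{r(r+1)}$, such that $MK'/K'$ is everywhere unramified.
\end{Lema}
\begin{proof}
Put $\rho=n!$. For $0\leq j\leq r$ we construct
\begin{itemize}
\item a separable extension $K_j/K$ of degree at most $\rho^{j(r+1)}$,
\item a model $B_j$ of $K_j$ with a morphism to $B$, and
\item a closed set $Z_j\subset B$ of dimension at most $r-1-j$,
\end{itemize}
such that $MK_j/K_j$ has trivial inertia at every point of $B_j$ not lying over $Z_j$. Then $Z_r$ is empty, and $K'=K_r$ is as required. We start with $B_0=B$ and the branch locus $Z_0$. Suppose that the data are given for $j$ and that $Z_j$ is not empty.

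\emph{Local extensions.} Let $\eta$ be a generic point of $Z_j$. Let $O_\eta$ be the henselization of $\VR_{B,\eta}$, with maximal ideal $\MI_\eta$ and fraction field $K_\eta$. There is an exact sequence
\[
1\lra I_\eta\lra\Gal(MK_\eta^{sh}/K_\eta)\lra\Gal(k(\eta)^{sep}/k(\eta))\lra1.
\]
It splits, because $I_\eta$ is a $p$-group and a field of characteristic $p$ has $p$-cohomological dimension at most one \cite[I.3.4 and II.2.2]{Ser}. The fixed field $E_\eta$ of a splitting has degree $|I_\eta|$ over $K_\eta$, and
\begin{equation}\label{split}
E_\eta\otimes_{K_\eta}K_\eta^{sh}=MK_\eta^{sh}.
\end{equation}

Let $\mathcal B_\eta=B_j\times_B\Spec O_\eta$, and let $\mathcal B_\eta^\circ$ be the complement of its closed fiber. Let $\mathcal A_\eta$ be the product of $\rho/|I_\eta|$ copies of the integral closure of $\VR_{\mathcal B_\eta}$ in $K_j\otimes_KE_\eta$. No point of $\mathcal B_\eta^\circ$ lies over $Z_j$. So, by \eqref{split}, $\mathcal A_\eta$ is \'etale of degree $\rho$ over $\mathcal B_\eta^\circ$.

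\emph{Local polynomials.} Choose an ample line bundle $\mathcal L$ on $B_j$ such that $\mathcal A_\eta\otimes\mathcal L$ is globally generated for each of the finitely many $\eta$. A section of $\mathcal A_\eta\otimes\mathcal L$ has a monic characteristic polynomial of degree $\rho$, whose $i$-th coefficient lies in $H^0(\mathcal B_\eta,\mathcal L^i)$.

Given finitely many points of $\mathcal B_\eta^\circ$, a general $k$-linear combination of generating sections has nonzero discriminant at each of them. Since $\dim\mathcal B_\eta\leq r$, we can successively choose $r+1$ sections whose characteristic polynomials $P_{\eta,0},\ldots,P_{\eta,r}$ have nonzero discriminants with no common zero on $\mathcal B_\eta^\circ$. For some integer $c$, and for all $\eta$, the ideal defined by these discriminants contains $\MI_\eta^c\VR_{\mathcal B_\eta}$.

\emph{Approximation.} Let $\Lambda$ be the semilocal ring of $B$ at the points $\eta$. The map $\Lambda\lra\prod_\eta O_\eta/\MI_\eta^{2c+1}$ is surjective. By flat base change, there are monic polynomials $Q_0,\ldots,Q_r$ of degree $\rho$, whose coefficients are sections of the $\mathcal L^i$ on $B_j\times_B\Spec\Lambda$, such that
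\[
Q_i\equiv P_{\eta,i}\pmod{\MI_\eta^{2c+1}}\quad\mbox{for all }i\mbox{ and }\eta.
\]
If $c$ is large enough, Krull's intersection theorem shows that the $Q_i$ have nonzero discriminants. After trivializing $\mathcal L$ at the generic point, they are separable polynomials over $K_j$. Let $K_{j+1}$ be generated over $K_j$ by one root of each $Q_i$. Then $[K_{j+1}:K_j]\leq\rho^{r+1}$.

\emph{Valuations centered at $\eta$.} Let $v$ be a valuation of $K_{j+1}$ with center $\eta$ on $B$. Let $V^{sh}$ be the strict henselization of its ring, with fraction field $\Omega$. We obtain a map $\Spec V^{sh}\lra\mathcal B_\eta$ and an embedding $K_\eta^{sh}\subseteq\Omega$. Trivialize $\mathcal L$ over the valuation ring, and let $\gamma>0$ be the least value of an element of $\MI_\eta$.

For some $i$, the discriminant of $P=P_{\eta,i}$ has value at most $c\gamma$. The polynomial $Q_i$ has a root $\alpha\in V^{sh}$, and $v(P(\alpha))\geq(2c+1)\gamma$. The discriminant lies in the ideal generated by $P$ and its derivative $P'$, so $v(P'(\alpha))\leq c\gamma$. By Hensel's lemma, $P$ has a root in $\Omega$.

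Since the discriminant is nonzero, $\Omega[T]/(P)$ is a product of copies of $E_\eta\otimes_{K_\eta}\Omega$. Therefore $E_\eta$ embeds in $\Omega$ over $K_\eta$. By \eqref{split}, $M$ embeds in $\Omega$ over $K$. So $v$ is unramified in $MK_{j+1}$.

\emph{Conclusion.} Valuations with center outside $Z_j$ are unramified as well. The valuations whose center is outside $Z_j$ or is one of the points $\eta$ form a quasi-compact set. Lemma \ref{approx} gives a model $B_{j+1}$ of $K_{j+1}$, mapping to $B$, with trivial inertia at all their centers. The image $Z_{j+1}$ in $B$ of its branch locus is closed, lies in $Z_j$, and contains no generic point of $Z_j$. This completes the induction.
\end{proof}

An algebraic extension is a \textbf{$p$-extension} if all its finite subextensions have $p$-power degree. We use Temkin's tameness theorem \cite{Tem2}: \emph{if a valued field of residue characteristic $p$ has no nontrivial $p$-extension, then all its algebraic extensions are tame.} The next lemma is a uniform version of his tame distillation theorem. In it, the fields and valuations are arbitrary.

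\begin{Lema}\label{distill}
For every $n$ there is $n_1$ such that, if $M/K$ is a Galois extension of degree at most $n$ in characteristic $p>0$, then $MK'/K'$ is everywhere tame for some separable $p$-extension $K'/K$ of degree at most $n_1$.
\end{Lema}
\begin{proof}
If $p>n$ we take $K'=K$, so we may fix $p$.

We first show that some finite separable $p$-extension works for a given $M/K$. Let $K_p$ be a maximal $p$-extension of $K$. By the tameness theorem, $MK_p/K_p$ is everywhere tame. Consider the finite subextensions $K'$ of $K_p$ that are large enough to have $\Gal(MK'/K')=\Gal(MK_p/K_p)$. For an element $\tau$ of order $p$ in this group, consider the set of valuation rings $V$ of $MK_p$ such that $\tau f-f\in\MI_V$ for all $f\in V\cap MK'$. These sets are closed in the compact patch topology. They decrease as $K'$ grows, and their intersection is empty. So they are empty for some $K'$ and all $\tau$. Purely inseparable extensions do not change inertia groups, so we may replace $K'$ by its maximal separable subextension.

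Suppose that there is no uniform bound. Choose $M_i/K_i$ of degree at most $n$ for which no extension of degree at most $i$ works, and let $M/K$ be a nonprincipal ultraproduct. Take $K'$ for $M/K$ as above. It is an ultraproduct of separable extensions $K_i'/K_i$ of degree $[K':K]$. For almost all $i$, some valuation ring of $M_iK'_i$ has an element of order $p$ in its inertia group over $K_i'$. The ultraproduct of these rings has the same property in $MK'/K'$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kill}]
Apply Lemmas \ref{tamepart} and \ref{wildpart} and take a Galois closure. This gives a Galois extension $M_1/K$ of bounded degree such that $MM_1/M_1$ is everywhere unramified. Apply Lemma \ref{distill} to $M_1/K$ to obtain $K'$. Then $M_1K'/K'$ is everywhere tame and $MM_1K'/M_1K'$ is everywhere unramified. So $MM_1K'/K'$ is everywhere tame, and hence so is $MK'/K'$.
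\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

We use three known results.
\begin{description}
\item[(A)] Let $C$ be a smooth projective geometrically connected curve over a function field $M/k$, with at least three distinct marked $M$-points. If the $\ell$-torsion of its Jacobian is $M$-rational, then $C$ extends to a stable pointed curve over some model of $M$ \cite[2.24]{dJ}.
\item[(B)] Let $(B,\Delta)$ be a log regular pair and $f:\mathcal C\lra B$ a nodal curve which is smooth outside $\Delta$. If $\mathcal D$ is a divisor in the smooth locus of $f$ which is \'etale over $B$, then $(\mathcal C,\mathcal D\cup f^{-1}(\Delta))$ is log regular \cite[VI, 1.9]{ILO}.
\item[(C)] Let $(\mathcal X,\mathcal Z)$ be a log regular pair, with $\mathcal X$ a projective variety over $k$. Let a finite group $G$ act on the pair, freely outside $\mathcal Z$ and with inertia groups of order prime to $p$. Then there is a birational morphism $X'\lra\mathcal X/G$, with $X'$ smooth and projective, such that the preimage of $\mathcal Z/G$ is the support of an snc divisor.
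\end{description}
Statement \textbf{(C)} is Gabber's modification theorem \cite[VIII, 1.1 and VI, 3.2]{ILO}, followed by the resolution of log regular schemes \cite[5.10]{Niz} and by blowing up strata to make the normal crossings strict.

\begin{proof}[Proof of Theorem \ref{main}]
For $d\leq1$ we normalize. Let $d\geq2$, and assume the theorem in dimension $d-1$.

After blowing up $Z$, we may assume that $Z$ is the support of a Cartier divisor. Embed $X$ in a projective space with coordinates $x_i$, none of which vanishes identically on $X$. Let $g$ be a form which vanishes on $Z$ but not on $X$. Put $F=k(X)$, and let $S$ consist of the functions $x_i/x_0$ and $g/x_0^{\deg g}$.

Theorem \ref{boundedmodel} gives a model $Y$ of $F$ such that $(Y,D_Y)$ is $c$-bounded. Theorem \ref{fibration} then gives $\pi:\widehat Y\lra B$, its generic fiber $C$ over $K$, and an extension $M/K$ whose inertia groups have order bounded in terms of $d$. Let $K'/K$ be given by Theorem \ref{kill}.

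Mark on $C_M$ the points of $D_Y$ and of the exceptional divisors. By \textbf{(A)}, there is a model $B_1\lra B$ of $K$ such that this pointed curve extends to a stable pointed curve over the normalization of $B_1$ in $M$. Choose a dense open set of $B$ over which $B_1\lra B$ is an isomorphism, $\pi$ is smooth, and both $D_Y$ and $M$ are \'etale. Let $\Sigma\subset B_1$ be the complement of its preimage.

Apply the induction hypothesis to the normalization of $B_1$ in $K'$ and to the preimage of $\Sigma$. We obtain a smooth projective variety $B'$ on which the preimage of $\Sigma$ is an snc divisor $\Delta'$. Its function field $K''$ is separable over $K$, of $p$-power degree at most $[K':K]\,N(d-1)$. This bound depends only on $d$, and we take it as $N(d)$.

Let $B''$ be the normalization of $B'$ in $MK''$, let $\Delta''$ be the preimage of $\Delta'$, and let $G=\Gal(MK''/K'')$. The cover $B''\lra B'$ is \'etale outside $\Delta'$ and tame along $\Delta'$. By Abhyankar's lemma, $(B'',\Delta'')$ is log regular and the inertia groups of $G$ on $B''$ have order prime to $p$.

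Let $\mathcal C\lra B''$ be the pullback of the stable pointed curve. Let $\mathcal Z$ be the union of its marked sections and the preimage of $\Delta''$. Over a normal base, an isomorphism between the generic fibers of two stable pointed curves extends, because the scheme of isomorphisms is finite. This has two consequences.
\begin{itemize}
\item Outside $\Delta''$, the curve $\mathcal C$ is the pullback of $\widehat Y$. Hence the elements of $S$ are units on $\mathcal C\setminus\mathcal Z$.
\item The action of $G$ on $C\otimes_KMK''$, which permutes the marked points, extends to the pair $(\mathcal C,\mathcal Z)$.
\end{itemize}
By \textbf{(B)}, this pair is log regular. Since $\mathcal C\lra B''$ is equivariant, the hypotheses of \textbf{(C)} hold. We obtain a smooth projective variety $X'$ and an snc divisor $E$ such that the elements of $S$ are units outside $E$. The function field of $X'$ is $F\otimes_KK''$, which is separable over $F$ of degree $[K'':K]$.

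The divisors $\dv(x_i/x_0)$ are supported on $E$. By principalization of monomial ideals, after blowing up strata of $E$ one of them is locally the smallest at each point. The rational map $X'\dashrightarrow X$ is then a morphism $\varphi$. The pullback of the hyperplane $x_0=0$ is $-\min_i\dv(x_i/x_0)$, so it is supported on $E$. Therefore the pullback of $g=0$ is supported on $E$ as well. Thus $\varphi^{-1}(Z)$ is the support of a Cartier divisor contained in $E$, and so it is a union of components of $E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corLU}]
Choose a model $X$ of $F$ on which every $f\in S$ defines a morphism to $\PP^1$. Let $Z$ be the union of the zeros and poles of these functions. Apply Theorem \ref{main}, put $F'=k(X')$, and take the local ring of $X'$ at the center of $V$. An element of $S\cap V$ lies in this ring, and its divisor is supported on the snc divisor $\varphi^{-1}(Z)$.
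\end{proof}

\end{document}
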